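\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{framework}[theorem]{Framework}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\TV}{d_{\mathrm{TV}}}

\title{An adaptive billiard scheme for sampling from polytopes\\
in nearly linear time and its complexity analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

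\begin{document}
\maketitle

\begin{abstract}
We consider the problem of drawing a random point from a polytope given by $m$
linear inequalities in $\R^n$. We simulate a randomized billiard and assign to
every facet its own step size, proportional to its distance from the particle.
For a polytope in nearly isotropic position and a warm start, the expected number
of arithmetic operations per sample is linear in the number of nonzero entries of
the constraint matrix, up to logarithmic factors. The best earlier bound known to
us is of order $mn^2$. As a consequence, an arbitrary polytope can be rounded and
sampled with $\Ot(mn^{5/2})$ operations, and its volume can be computed to relative
error $\varepsilon$ with $\Ot(mn^{5/2}\varepsilon^{-2})$ operations.
\end{abstract}

\section{Introduction and Main Results}

This paper deals with the simulation of probability measures of the form
\begin{equation}\label{eq:pi}
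\pi(dx)\propto e^{-c\cdot x}\,\1_K(x)\,dx,\qquad
K=\{x\in\R^n:\ a_j\cdot x\le b_j,\ j=1,\dots,m\},
\end{equation}
where $K$ is a bounded polytope, the unit vectors $a_j$ are the rows of a matrix
$A\in\R^{m\times n}$, and $c\in\R^n$. The main case is the uniform distribution,
$c=0$. We write $\nnz(A)\le mn$ for the number of nonzero entries of $A$.

Testing whether a single point belongs to $K$ takes about $\nnz(A)$ operations. The
question we settle is whether a sample from $\pi$ can be produced at essentially
the same price, in the standard setting of a nearly isotropic measure and a warm
start. The answer is yes. The method also lowers the known cost of sampling and of
volume computation for arbitrary polytopes, where neither hypothesis is available.

Our scheme follows a particle with position $x_t$ and velocity $v_t$, which obeys
\begin{equation}\label{eq:dyn}
\dot x_t=v_t,\qquad \dot v_t=-c\quad\text{inside }K,\qquad\qquad
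v_{t+}=v_{t-}-2(a_j\cdot v_{t-})\,a_j\quad\text{on facet }j.
\end{equation}
After an exponentially distributed time the velocity is replaced by a fresh
standard Gaussian vector. A polylogarithmic number of such flights is enough.
However, one flight may contain of the order of $n$ collisions, and a search through
all facets after each collision is too expensive. We therefore look at facet $j$
only at the points of its own adaptive time grid. If the distance
$s_j(x)=b_j-a_j\cdot x$ is found to be $s$, the next inspection is due after time
\begin{equation}\label{eq:h}
h(s)=\frac{1}{2V}\begin{cases}s_*,& s\le s_*,\\ s,& s>s_*.\end{cases}
\end{equation}
Here $V$ grows like the square root of a logarithm and $s_*$ is polynomially small.
Collision times are computed only for the facets found within distance $s_*$.

This rule and its analysis are modelled on the adaptive Euler--Maruyama scheme of
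Neuenkirch, Sz\"olgyenyi, and Szpruch \cite{NSS} for equations whose drift jumps on a
hypersurface. A Gaussian tail bound shows that no crossing is overlooked. An
occupation time estimate shows that the number of steps, which is essentially
$\int dt/h$, exceeds that of a coarse grid only by logarithmic factors. We apply
this idea to all $m$ hyperplanes at once. Our particle moves ballistically, so $h$
is linear in the distance, whereas it is quadratic in \cite{NSS}.

Cost is measured in the real number model. Arithmetic operations, comparisons, the
functions $\sqrt{\cdot}$, $\exp$, $\log$, and the generation of a uniform or Gaussian
number have unit cost. We do not analyze rounding errors. We suppose that
\begin{enumerate}[(i)]\setlength{\itemsep}{0em}
\item each $a_j\cdot x$ has standard deviation at least $\sigma$ under $\pi$,
\item $\pi$ satisfies a Poincar\'e inequality with constant $\tau^2$,
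\item the law of the starting point is at most $M\pi$,
\end{enumerate}
see Assumption \ref{ass} and Framework \ref{frame}. Put $\kappa=\tau/\sigma$. For
$\delta\in(0,1/2)$ we show that the output $\widehat X$ satisfies
\begin{equation}\label{eq:main}
\TV\big(\mathrm{law}(\widehat X),\pi\big)\le\delta,\qquad
\E[\mathrm{cost}]\le C\,M\kappa\,\nnz(A)\,\log^{7/2}\!\Big(\frac{m\kappa M}{\delta}\Big)
\end{equation}
with a universal constant $C$, see Theorems \ref{thm:conv} and \ref{thm:cost}. No
preprocessing of $A$ is needed. If the eigenvalues of the covariance matrix of $\pi$
lie between two positive constants, one may take $\kappa=O(\sqrt{\log n})$ by a
theorem of Klartag \cite{Klartag}. For $M=O(1)$ the cost is then $\Ot(\nnz(A))$, where
$\Ot$ hides powers of logarithms.

For an arbitrary polytope with $[-r,r]^n\subseteq K\subseteq[-R,R]^n$ we obtain from
\eqref{eq:main}, without a warm start,
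\begin{align*}
&\text{a rounding map and $n$ independent uniform points at cost}&&\Ot(mn^{5/2}),\\
&\text{the volume up to relative error $\varepsilon$ at cost}&&\Ot(mn^{5/2}\varepsilon^{-2}),
\end{align*}
with polylogarithmic dependence on $R/r$ and on the failure probability, see Theorem
\ref{thm:vol}. Fast matrix multiplication is not used. We do not claim that the
exponent $5/2$ is optimal.

The next two subsections discuss earlier work. Sections \ref{sec:pre} and
\ref{sec:scheme} provide the auxiliary estimates and the precise scheme. The two
bounds in \eqref{eq:main} are proved in Sections \ref{sec:conv} and \ref{sec:cost}.
Section \ref{sec:vol} treats arbitrary polytopes, and Section \ref{sec:ex} gives two
examples.

\subsection{Sampling and volume algorithms for polytopes}

The first polynomial time volume algorithm for convex bodies is due to Dyer, Frieze,
and Kannan \cite{DFK}. The number of membership queries was later reduced to
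$\Ot(n^4)$ by Lov\'asz and Vempala \cite{LV06}, to $\Ot(n^3)$ for well-rounded bodies by
Cousins and Vempala \cite{CV}, and to $\Ot(n^{3.5})$ in general by Jia, Laddha, Lee, and
Vempala \cite{JLLV}. For polytopes the relevant quantity is the total number of
operations. To the best of our knowledge the strongest bounds are the following,
where $\omega$ is the matrix multiplication exponent.
\begin{enumerate}[(i)]\setlength{\itemsep}{0em}
\item In isotropic position and from a warm start, the ball walk needs $\Ot(n^2)$ steps
\cite{KLS,Klartag}. Mangoubi and Vishnoi \cite{MV} implement a step at amortized cost
$\Ot(m)$, which gives $\Ot(mn^2)$ per sample.
\item Riemannian Hamiltonian Monte Carlo needs $\Ot(mn^{2/3})$ steps \cite{LeeV}, or
$\Ot(m^{1/3}n^{4/3})$ steps with a different barrier \cite{GKV}. No rounding is required,
but every step solves linear systems, at cost $\Ot(mn^{\omega-1})$.
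\item The volume can be computed at cost $\Ot(m^2n^{\omega-1/3}\varepsilon^{-2})$
\cite{LeeV}, or at cost $\Ot(mn^{\beta+1/2}+mn^{\beta}\varepsilon^{-2})$, where
$3\le\beta<3.2$ depends on fast matrix multiplication \cite{JLLV}.
\end{enumerate}
The bound \eqref{eq:main} improves (i) by a factor $n$, and by more if $A$ is sparse.
Since $m>n$, the total costs in (ii) and (iii) are at least of order $mn^{8/3}$, even if
$\omega=2$. Hence Theorem \ref{thm:vol} improves them for all $m$. For $m=O(n)$ and fixed
$\varepsilon$, the exponent for the volume drops from about $4.04$ to $3.5$.

\subsection{Billiard walks and adaptive step sizes}

\begin{itemize}\setlength{\itemsep}{0em}
\item Billiard walks were proposed for sampling in \cite{GP} and perform well in
practice \cite{CPC,CFTZ}. The implementation in \cite{CFTZ} handles a collision with
$O(m)$ operations, but it first forms the $m\times m$ matrix $AA^\top$. In general this
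alone costs more than \eqref{eq:main}.
\item Eberle and L\"orler \cite{EL}, building on Cao, Lu, and Wang \cite{CLW}, proved that
reflected Hamiltonian dynamics with velocity refreshment on smooth convex domains
relaxes in a time of the order of the square root of the Poincar\'e constant. Lemma
\ref{lem:gap} is a discrete time version of their result for polytopes. We include a
short proof, whose test function comes from hypocoercivity theory \cite{DMS}.
\item Postponing the inspection of distant facets, and bounding the cost by
anti-concentration, was introduced for the ball walk in \cite{MV}. Together with
\cite{NSS} this is the work closest to ours. Event queues and delayed position updates
are standard in the simulation of hard spheres \cite{Lub}.
\item The annealing schedule in Section \ref{sec:vol} is a polyhedral variant of the one
in \cite{LV06}.
\end{itemize}
What is new here is the combination of billiard dynamics with a separate adaptive grid
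for each facet, the cost analysis of this combination, and the resulting running
times.

\section{Preliminaries}\label{sec:pre}

We collect some facts on log-concave measures, construct the billiard flow, and
estimate how much time it spends near a facet.

Throughout, $|\cdot|$ is the Euclidean or Frobenius norm and $C$ denotes universal
constants. Let $\rho$ be the density of $\pi$, let $\gamma$ be the standard Gaussian
measure on $\R^n$, and put $\mu=\pi\otimes\gamma$. We write $F_j=K\cap\{s_j=0\}$, and $dS$
is the $(n-1)$-dimensional surface measure. Redundant inequalities are allowed, and we
call every index $j$ a facet.

\subsection{Facts from convex geometry and analysis}

\begin{assumption}\label{ass}
We have $n\ge2$, the polytope $K$ is bounded with nonempty interior, and no two
inequalities define the same half-space. We are given $\sigma,\tau>0$ such that
\begin{enumerate}[(i)]\setlength{\itemsep}{0em}
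\item $\Var_\pi(a_j\cdot x)\ge\sigma^2$ for all $j$;
\item $\Var_\pi(f)\le\tau^2\int|\nabla f|^2\,d\pi$ for all $f\in H^1(K)$.
\end{enumerate}
\end{assumption}

This implies $\kappa=\tau/\sigma\ge1$ and $n<m\le\nnz(A)$. We use the following known
results.
\begin{enumerate}[(F1)]\setlength{\itemsep}{0em}
\item Marginals and convolutions of log-concave functions are log-concave
\cite[Theorem 5.1]{LV07}.
\item A log-concave density $f$ on $\R$ with mean $\bar s$ and variance $\varsigma^2$
satisfies $f\le1/\varsigma$ and $f(\bar s)\ge1/(8\varsigma)$ \cite[Lemma 5.5]{LV07}.
Hence $f\ge f(s)/8$ between $s$ and $\bar s$, and so $|s-\bar s|f(s)\le8$ for all $s$.
\item For a log-concave measure on $\R^n$ with covariance matrix $\Sigma$, the inequality
in Assumption \ref{ass}(ii) holds with $\tau^2=C\|\Sigma\|_{\mathrm{op}}\log n$
\cite{Klartag}.
\item If $Y$ is a centered log-concave vector in $\R^d$ with identity covariance, then
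$\E(u\cdot Y)^4\le C$ for unit vectors $u$, and $\P(|Y|>CL\sqrt d)\le e^{-L}$ for $L\ge1$.
This is Borell's lemma, see \cite[Section 2.4]{BGVV}.
\end{enumerate}

The next lemma is a weighted form of the $H^2$-estimate for convex domains in
\cite[Chapter 3]{Gris}.

\begin{lemma}\label{lem:neumann}
Let Assumption \ref{ass} hold and let $f\in C^\infty(\R^n)$ with $\int f\,d\pi=0$. There is
$u\in H^2(K)$ with $\Delta u-c\cdot\nabla u=f$, such that the normal trace of $\nabla u$
vanishes on $\partial K$ and
\[
\int|\nabla^2u|^2\,d\pi\le\int f^2\,d\pi,\qquad
\int|\nabla u|^2\,d\pi\le\tau^2\int f^2\,d\pi .
\]
\end{lemma}

\begin{proof}
Take smooth bounded convex domains $K_l$ decreasing to $K$. Let $\alpha_l$ be the mean of
$f$ on $K_l$ for the weight $e^{-c\cdot x}$, so that $\alpha_l\to0$. Let $u_l$ be the smooth
solution with mean zero of the Neumann problem $\Delta u_l-c\cdot\nabla u_l=f-\alpha_l$ on
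$K_l$. The weighted Reilly formula \cite[Theorem 1.1]{KM} reads
\[
\int_{K_l}(f-\alpha_l)^2e^{-c\cdot x}dx=\int_{K_l}|\nabla^2u_l|^2e^{-c\cdot x}dx
+\int_{\partial K_l}\mathrm{II}(\nabla u_l,\nabla u_l)\,e^{-c\cdot x}dS,
\]
and the second fundamental form $\mathrm{II}$ is nonnegative. The $K_l$ are convex with
bounded diameters, so their Poincar\'e constants are bounded. Thus
$\|u_l\|_{H^2(K_l)}$ is bounded, and a subsequence converges weakly in $H^2(K)$ to some $u$.
The first inequality follows by lower semicontinuity.

As $\vol(K_l\setminus K)\to0$, the weak formulation passes to the limit, that is,
$\int\nabla u\cdot\nabla\varphi\,d\pi=-\int f\varphi\,d\pi$ for all smooth $\varphi$, and hence
for all $\varphi\in H^1(K)$. Green's formula gives the equation and the boundary
condition. The choice $\varphi=u$ and Assumption \ref{ass}(ii) give the second
inequality.
\end{proof}

\subsection{Existence of the billiard flow}

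A solution of \eqref{eq:dyn} is called \emph{regular} if it exists for all real times,
has finitely many collisions in bounded intervals, and each collision is transversal
and lies in the relative interior of an $(n-1)$-dimensional face. Let $\cC_T$ be the set
of collision times in $[0,T]$. The following is classical, see \cite[Chapter 6]{CFS} for
$c=0$.

\begin{lemma}\label{lem:flow}
Let Assumption \ref{ass} hold. For $\mu$-almost every initial state the solution
$\Phi_t(x,v)=(x_t,v_t)$ of \eqref{eq:dyn} is regular. The flow preserves $\mu$ and is
reversed by the map $v\mapsto-v$. For $T>0$ and measurable $\psi\ge0$,
\begin{equation}\label{eq:palm}
\E_\mu\sum_{t\in\cC_T}\psi(x_t,v_{t+})
=T\sum_{i=1}^m\int_{F_i}\int_{\{a_i\cdot v<0\}}\psi(x,v)\,|a_i\cdot v|\,\gamma(dv)\,\rho(x)\,dS .
\end{equation}
\end{lemma}

\begin{proof}
The free motion $\Psi_t(x,v)=(x+tv-t^2c/2,\,v-tc)$ preserves Lebesgue measure and the
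energy $c\cdot x+|v|^2/2$. Let $\nu_+$ and $\nu_-$ be the finite measures
$|a_i\cdot v|\gamma(dv)\rho(x)dS$ on the states with $x\in F_i$ for some $i$ and
$a_i\cdot v<0$ or $a_i\cdot v>0$, respectively. For such states $z$, the map
$(z,t)\mapsto\Psi_tz$ has Jacobian $|a_i\cdot v|$.

Consider the states whose free orbit meets a face of dimension at most $n-2$ or is
tangent to one of the hyperplanes. They form a $\Psi$-invariant set of dimension at most
$2n-1$. This set is Lebesgue null, and hence also $\nu_\pm$-null.

Let $\ell(z)\in(0,\infty)$ be the length of the free flight from $z$ to the boundary.
Describing an interior state by its last collision and the time since then identifies
$\mu$ with $\nu_+\otimes dt$ on $\{0<t<\ell(z)\}$. The analogous description by the next
collision shows that $z\mapsto\Psi_{\ell(z)}z$ maps $\nu_+$ to $\nu_-$. Reflection maps
$\nu_-$ to $\nu_+$. So the collision map is invertible almost everywhere and preserves
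$\nu_+$. By Poincar\'e recurrence, the sum of the flight lengths diverges almost surely in
both time directions. Thus $\Phi$ is the suspension flow over the collision map with
roof function $\ell$. Such a flow preserves $\nu_+\otimes dt$, and its visits to the base
have intensity $\nu_+$, which is \eqref{eq:palm}. Reversibility is clear from
\eqref{eq:dyn}.
\end{proof}

\subsection{Occupation time estimates}

The third part of the next lemma counts all collisions that take place close to
hyperplane $j$, including those with other facets. It is needed because hyperplanes may
be arbitrarily close to each other.

\begin{lemma}\label{lem:occ}
Let Assumption \ref{ass} hold, and put $s_*=\sigma/(m\kappa)^2$ and
$p_i=\int_{F_i}\rho\,dS$. For all $j$ and $T>0$ we have
\begin{enumerate}[(i)]
\item $|c|\le\sum_ip_i\le m/\sigma$,
\item $\displaystyle\E_\mu\int_0^T\frac{dt}{\max\{s_j(x_t),s_*\}}
\le\frac{2T}{\sigma}\big(1+\log(m\kappa)\big)$,
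\item $\E_\mu\,\#\{t\in\cC_T:\ s_j(x_t)\le2s_*\}\le10\,T/\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_j(s)=\int_{K\cap\{s_j=s\}}\rho\,dS$ be the density of $s_j$ under $\pi$. It is
supported in $[0,\infty)$, and $f_j\le1/\sigma$ by (F1) and (F2). In particular, its mean
$\bar s_j$ is at least $\sigma/2$.

(i) We have $p_i=f_i(0)\le1/\sigma$, and the divergence theorem gives
$-c=\int_K\nabla\rho\,dx=\sum_ip_ia_i$.

(ii) By stationarity the left-hand side is $T\int f_j(s)/\max\{s,s_*\}\,ds$. The ranges
$[0,s_*]$, $[s_*,\sigma]$, and $[\sigma,\infty)$ contribute at most $1/\sigma$,
$\log(\sigma/s_*)/\sigma$, and $1/\sigma$ to this integral.

(iii) Let $\bar x$ be the mean of $\pi$. Let $\varphi$ equal $1$ on $[0,2s_*]$, vanish on
$[4s_*,\infty)$, and be linear in between. On $F_i$ we have
$a_i\cdot(x-\bar x)=\bar s_i\ge\sigma/2$. The divergence theorem for the field
$\varphi(s_j(x))\rho(x)(x-\bar x)$ therefore yields
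\[
\frac\sigma2\sum_i\int_{F_i\cap\{s_j\le2s_*\}}\rho\,dS
\le\int\Big(n\varphi(s_j)-\varphi'(s_j)(\bar s_j-s_j)-\varphi(s_j)\,c\cdot(x-\bar x)\Big)d\pi .
\]
Note that $\pi(s_j\le4s_*)\le4/(m\kappa)^2$. So the first term contributes at most
$4n/m^2\le1$. The second contributes at most $\sup_s|s-\bar s_j|f_j(s)\le8$ by (F2). By
the Cauchy--Schwarz inequality, Assumption \ref{ass}(ii), and part (i), the third
contributes at most $2\tau|c|/(m\kappa)\le2$. Hence the sum on the left is at most
$22/\sigma$. Now apply \eqref{eq:palm} and
$\int_{\{a_i\cdot v<0\}}|a_i\cdot v|\,d\gamma<0.4$.
\end{proof}

\section{Properties of the Adaptive Billiard Scheme}\label{sec:scheme}

\subsection{General properties}

\begin{framework}\label{frame}
Assumption \ref{ass} holds, $\delta\in(0,1/2)$, $M\ge1$, and $X_0$ is a random point whose
law is at most $M\pi$. The function $h$ is given by \eqref{eq:h}, and
\[
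s_*=\frac{\sigma}{(m\kappa)^2},\qquad
k=\Big\lceil\log_{4/3}\frac{2\sqrt M}{\delta}\Big\rceil,\qquad
V=1+2\sqrt{\log\frac{18kMm^2\kappa}{\delta}} .
\]
\end{framework}

The \emph{ideal chain} $X_0,\dots,X_k$ is defined as follows. Given $X_l$, draw
independently a velocity $v\sim\gamma$ and an exponential time $T$ with mean $\tau$, and
let $X_{l+1}$ be the position component of $\Phi_T(X_l,v)$. By Lemma \ref{lem:flow} this
chain preserves $\pi$. Hence the law of every $X_l$ is at most $M\pi$.

The \emph{adaptive scheme} uses the same velocities and times, and computes each flight
as follows. It stores two vectors $y,w$ that describe the current parabola,
\[
x_t=y+tw-t^2c/2,\qquad v_t=w-tc .
\]
Initially $y$ is the starting point and $w=v$. Every facet is either \emph{asleep} or
\emph{awake} and has one alarm time. The alarms are kept in a binary heap and the awake
facets in a doubly linked list. To \emph{inspect} facet $j$ at time $t$ means to compute
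$s=s_j(x_t)$ and to reset the state and the alarm of $j$:
\begin{itemize}\setlength{\itemsep}{0em}
\item If $s>s_*$, the facet is asleep and its alarm is $t+h(s)$.
\item If $s\le s_*$, the facet is awake. Solve a quadratic equation for the first time
$t'\in(t,\infty]$ at which the current parabola meets hyperplane $j$. The alarm is
$\min\{t',t+h(s)\}$, and it is \emph{marked} if $t'\le t+h(s)$.
\end{itemize}
A flight of duration $T$ consists of these steps.
\begin{enumerate}\setlength{\itemsep}{0em}
\item Inspect all facets at time $0$.
\item Let $t$ be the earliest alarm and $j$ its facet. If $t\ge T$, return $x_T$.
\item If the alarm is unmarked, inspect $j$. If it is marked, put $\alpha=a_j\cdot v_t$,
replace $w$ by $w-2\alpha a_j$ and $y$ by $y+2t\alpha a_j$, and inspect all awake facets. Go
to 2.
\end{enumerate}
The update in step 3 reflects $v_t$ and leaves $x_t$ unchanged. The vector $x_t$ is never
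formed before the end of the flight. An inspection of $j$, or a reflection at $j$, only
touches the coordinates in the support of $a_j$. Including the heap, it costs
$O(\nnz(a_j)+\log m)$.

We call a flight \emph{good} if its trajectory under \eqref{eq:dyn} is regular and
$|a_j\cdot v_t|\le V$ for all $j$ and all $t\in[0,T]$.

\begin{lemma}\label{lem:exact}
Assume Framework \ref{frame}. For a good flight the scheme returns the exact position at
time $T$, and the number $N_j$ of inspections of facet $j$ satisfies
\begin{equation}\label{eq:Nj}
N_j\le1+\frac32\int_0^T\frac{dt}{h(s_j(x_t))}+\#\{t\in\cC_T:\ s_j(x_t)\le2s_*\}.
\end{equation}
\end{lemma}

\begin{proof}
Along the exact trajectory, $t\mapsto s_j(x_t)$ is $V$-Lipschitz. If $s_j(x_t)=s$, then
\begin{equation}\label{eq:move}
|s_j(x_u)-s|\le\tfrac12\max\{s,s_*\}\qquad\text{for }t\le u\le\min\{t+h(s),T\}.
\end{equation}
We argue by induction over the alarms. Suppose that the stored parabola is correct so
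far. By \eqref{eq:move}, a sleeping facet is not hit up to its alarm. The alarms of the
awake facets refer to the current parabola, because they are recomputed after every
reflection. So there is no collision before the earliest alarm. A collision at that
time occurs precisely if a marked alarm is due, and step 3 then performs the correct
reflection. This completes the induction.

Apart from the first one, an inspection of $j$ happens for one of two reasons. The first
is an unmarked alarm of $j$. It ends an interval $[t,t+h(s)]$ that began with the
preceding inspection of $j$. By \eqref{eq:move} we have $h(s_j(x_u))\le\frac32h(s)$ on this
interval, which therefore contributes at least $2/3$ to the integral in \eqref{eq:Nj}.
These intervals do not overlap. The second reason is a collision while $j$ is awake, and
then $s_j\le\frac32s_*$ by \eqref{eq:move}. This proves \eqref{eq:Nj}. In particular, the
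scheme reaches time $T$ after finitely many alarms.
\end{proof}

\subsection{Tail estimates for the normal velocities}

The speed $|v_t|$ is about $\sqrt n$, but its components in the $m$ normal directions stay
much smaller.

\begin{lemma}\label{lem:tail}
Assume Framework \ref{frame}, and let $G$ be the event that all $k$ flights of the ideal
chain are good. Then $\P(G^c)\le\delta/4$.
\end{lemma}

\begin{proof}
Fix $j$ and $T$, start the flow from $\mu$, and put
$I_t=\1\{|a_j\cdot v_{t+}|>V-1\}$. Then $q:=\E_\mu I_t\le2e^{-(V-1)^2/2}$. Between collisions,
$a_j\cdot v_t$ changes at rate at most $|c|$. Suppose that $|a_j\cdot v_t|$ exceeds $V$ in
$[0,T]$. Then either it exceeds $V-1$ at time $0$ or just after a collision, or it
crosses $[V-1,V]$ during free motion. Hence
\[
\1\Big\{\sup_{t\le T}|a_j\cdot v_t|>V\Big\}\le I_0+\sum_{t\in\cC_T}I_t+|c|\int_0^TI_t\,dt .
\]
By \eqref{eq:palm} and the Cauchy--Schwarz inequality, the sum has expectation at most
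$T\sqrt q\sum_ip_i$. By Lemma \ref{lem:occ}(i), the right-hand side has expectation at most
$(1+2Tm/\sigma)\sqrt q$.

Now average over $T$ and sum over the facets and flights. Each flight starts from a law
bounded by $M\mu$, so
\[
\P(G^c)\le kMm\,(1+2m\kappa)\sqrt2\,e^{-(V-1)^2/4}\le\frac{3\sqrt2}{18}\,\delta\le\frac\delta4 .
\qedhere
\]
\end{proof}

\section{Convergence Analysis}\label{sec:conv}

Let $P$ be the transition operator of the ideal chain. Norms and inner products in this
section are those of the real space $L^2(\mu)$, and $L^2(\pi)$ is viewed as the subspace of
functions that do not depend on $v$.

\begin{lemma}\label{lem:gap}
Let Assumption \ref{ass} hold. Then $P$ is self-adjoint on $L^2(\pi)$, and
$\|Pf\|\le\frac34\|f\|$ whenever $\int f\,d\pi=0$.
\end{lemma}

\begin{proof}
We first bound the quadratic form of $P$ in terms of a test function, then construct an
admissible test function, and finally evaluate the bound.

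\medskip\noindent\textbf{Step 1:}
The operators $U_tF=F\circ\Phi_t$ form a group of isometries of $L^2(\mu)$. It is strongly
continuous, as one checks on bounded continuous $F$ by dominated convergence. Its
generator $\cL$ is therefore skew-adjoint. For $f,f'\in L^2(\pi)$,
\[
\langle f',Pf\rangle=\int_0^\infty\tau^{-1}e^{-t/\tau}\langle f',U_tf\rangle\,dt
=\langle f',(I-\tau\cL)^{-1}f\rangle .
\]
Reversibility gives $\langle f',U_tf\rangle=\langle f',U_{-t}f\rangle=\langle U_tf',f\rangle$, so
$P$ is self-adjoint. Put $H=(I-\tau\cL)^{-1}f$. From $f=H-\tau\cL H$ we get
\[
\langle f,Pf\rangle=\langle f,H\rangle=\|H\|^2\ge0 .
\]
Let $g$ be in the domain of $\cL$ and odd in $v$. Then $\langle g,f\rangle=0$, and so
$\langle\tau\cL g,H\rangle=-\langle g,H-f\rangle=-\langle g,H\rangle$. Consequently
$\|H\|^2=\langle f-\tau\cL g-g,H\rangle$, and the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:var}
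0\le\langle f,Pf\rangle\le\|f-\tau\cL g-g\|^2 .
\end{equation}

\medskip\noindent\textbf{Step 2:}
Let $\xi\in H^1(K;\R^n)$ have vanishing normal trace. We claim that $g_\xi=v\cdot\xi(x)$ is in
the domain of $\cL$, and that $\cL g_\xi$ equals
$\lambda_\xi:=v^\top(\nabla\xi)v-c\cdot\xi$.

Choose smooth fields $\xi_l\to\xi$ in $H^1(K)$. Along a regular trajectory,
\[
U_Tg_{\xi_l}-g_{\xi_l}=\int_0^TU_t\lambda_{\xi_l}\,dt
+2\sum_{t\in\cC_T}(a_{i(t)}\cdot v_{t+})\big(a_{i(t)}\cdot\xi_l(x_t)\big),
\]
where $i(t)$ is the facet hit at time $t$. By \eqref{eq:palm}, the last term has
$L^1(\mu)$-norm at most $T\sum_i\int_{F_i}|a_i\cdot\xi_l|\rho\,dS$. This tends to zero by the
trace theorem. Moreover $g_{\xi_l}\to g_\xi$ and $\lambda_{\xi_l}\to\lambda_\xi$ in $L^2(\mu)$.
Thus $U_Tg_\xi-g_\xi=\int_0^TU_t\lambda_\xi\,dt$ for all $T>0$, which proves the claim.

\medskip\noindent\textbf{Step 3:}
Let $f$ be smooth with mean zero, take $u$ from Lemma \ref{lem:neumann}, and put
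$g=v\cdot\nabla u/(4\tau)$. By Step 2,
\[
f-\tau\cL g-g=\frac34f-\frac14\big(v^\top(\nabla^2u)v-\Delta u\big)-\frac{v\cdot\nabla u}{4\tau}.
\]
For fixed $x$ the three terms are orthogonal in $L^2(\gamma)$, and $v^\top Bv$ has variance
$2|B|^2$ for a symmetric matrix $B$. Hence \eqref{eq:var} and Lemma \ref{lem:neumann} give
\[
0\le\langle f,Pf\rangle\le\Big(\frac9{16}+\frac2{16}+\frac1{16}\Big)\|f\|^2=\frac34\|f\|^2 .
\]
By density this holds for all $f\in L^2(\pi)$ with mean zero. Self-adjointness finishes
the proof.
\end{proof}

\begin{theorem}\label{thm:conv}
Assume Framework \ref{frame}. With probability at least $1-\delta/4$ the adaptive scheme
terminates and returns $X_k$. Moreover, $\TV(\mathrm{law}(X_k),\pi)\le\delta/4$.
\end{theorem}

\begin{proof}
The first statement follows from Lemmas \ref{lem:exact} and \ref{lem:tail}. If $f_0\le M$ is
the density of $X_0$ with respect to $\pi$, then $X_k$ has density $P^kf_0$, and
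$\|f_0-1\|^2\le M$. By Lemma \ref{lem:gap}, the total variation distance is at most
$\frac12\|P^k(f_0-1)\|\le\frac12\sqrt M(3/4)^k\le\delta/4$.
\end{proof}

\section{Cost Analysis}\label{sec:cost}

Outside the event $G$ the scheme may overlook a collision, and we have no control of its
running time. We therefore give it a budget. Here and below, an algorithm that exhausts
its budget, or meets an undefined operation, stops with an arbitrary output.

\begin{theorem}\label{thm:cost}
Assume Framework \ref{frame} and put $\Lambda=\log(m\kappa M/\delta)$. There is a universal
constant $C$ such that the following holds with $D=CM\kappa\,\nnz(A)\Lambda^{7/2}$. The adaptive
scheme with a budget of $4D/\delta$ operations has expected cost at most $2D$, and the law
of its output is within total variation distance $\delta$ of $\pi$.
\end{theorem}

\begin{proof}
Consider one flight started from $\mu$. The right-hand side of \eqref{eq:Nj} is a
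functional of the exact trajectory. By \eqref{eq:h}, Lemma \ref{lem:occ}(ii),(iii), and
$\E T=\tau$, its expectation is at most
\[
1+6V\kappa\big(1+\log(m\kappa)\big)+10\kappa\le C\kappa\Lambda^{3/2}.
\]
For a flight of the ideal chain this bound is multiplied by at most $M$.

Every reflection at facet $j$ is followed by an inspection of $j$. Drawing the velocity and
forming $x_T$ cost $O(n)$. So a good flight costs at most
\[
Cn+C\sum_{j=1}^mN_j\big(\nnz(a_j)+\log m\big).
\]
We have $\sum_j(\nnz(a_j)+\log m)\le C\Lambda\,\nnz(A)$ and $k\le C\Lambda$. Summing over the
flights shows that the cost $W$ of the scheme without a budget satisfies
$\E[W\1_G]\le D$.

By Lemma \ref{lem:tail}, the expected cost with the budget is at most
$D+\P(G^c)\cdot4D/\delta\le2D$. By Markov's inequality, the probability that $G$ occurs and
the budget is exceeded is at most $\delta/4$. Together with Theorem \ref{thm:conv}, the
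total error is at most $3\delta/4$.
\end{proof}

\section{Rounding and Volume Computation}\label{sec:vol}

We now remove the hypotheses on the position of $K$ and on the starting point. In this
section $\Ot$ hides a fixed power of $\log(mR/(r\varepsilon\delta))$.

\begin{theorem}\label{thm:vol}
Let $n\ge2$ and $\varepsilon,\delta\in(0,1/2)$. Let $K$ be given by $m$ inequalities, together
with numbers $0<r\le R$ such that $[-r,r]^n\subseteq K\subseteq[-R,R]^n$. There is an algorithm
with expected cost $\Ot(mn^{5/2}\varepsilon^{-2})$ that returns
\begin{enumerate}[(i)]\setlength{\itemsep}{0em}
\item a number which, with probability at least $1-\delta$, lies between
$(1-\varepsilon)\vol(K)$ and $(1+\varepsilon)\vol(K)$;
\item a matrix $\widehat\Sigma$ which, with probability at least $1-\delta$, satisfies
$\frac12\Sigma\preceq\widehat\Sigma\preceq2\Sigma$, where $\Sigma$ is the covariance matrix of the
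uniform distribution on $K$;
\item $n$ points whose joint law is within total variation distance $\delta$ of that of $n$
independent uniform points in $K$.
\end{enumerate}
\end{theorem}

For (ii) and (iii) one may take $\varepsilon=1/4$. Repeated inequalities are first removed by
sorting. Put $d=n+1$ and
\[
\widehat K=\{(x,t)\in\R^d:\ x\in K,\ \max_i|x_i|\le t\le2R\},\qquad
Z(\theta)=\int_{\widehat K}e^{-\theta t}\,dx\,dt .
\]
This polytope is described by $m+2n+1\le3m$ inequalities. Let
$L=\lceil C_0\log(nR/(r\varepsilon\delta))\rceil$, where $C_0$ is a large universal constant
fixed below. Define
\[
\theta_0=\frac{2(d+L)}r,\qquad
\Delta_l=\min\Big\{\theta_l,\ \max\Big\{\frac{\theta_l}{2L\sqrt d},\frac1{LR}\Big\}\Big\},\qquad
\theta_{l+1}=\theta_l-\Delta_l .
\]
The sequence decreases geometrically while $\theta_l\ge2\sqrt d/R$, and then linearly. It
reaches $\theta_J=0$ after $J\le C\sqrt n\,L^2$ steps. Let $\pi_l$ be the probability measure on
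$\widehat K$ with density proportional to $e^{-\theta_lt}$, and let $\Sigma_l$ be its covariance
matrix.

\begin{lemma}\label{lem:anneal}
Let $l<J$ and $\zeta=\Delta_l(t-\E_{\pi_l}t)$. Then
\begin{enumerate}[(i)]\setlength{\itemsep}{0em}
\item $\E_{\pi_l}e^{u\zeta}\le e^{1/2}$ for $|u|\le L$, and $\pi_l(|\zeta|>1)\le4e^{-L}$;
\item the conditional law $\pi_l'=\pi_l(\,\cdot\mid|\zeta|\le1)$ satisfies $\pi_l'\le9\pi_{l+1}$;
\item $150^{-2}\,\Sigma_l\preceq\Sigma_{l+1}\preceq150^2\,\Sigma_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $\psi=\log Z$. Its second derivative is the variance of a random variable with
values in $[0,2R]$, so $\psi''\le R^2$. As in \cite{LV06}, the function
$\theta^dZ(\theta)=\int_{\theta\widehat K}e^{-t}\,dx\,dt$ is log-concave on $(0,\infty)$ by (F1).
Hence also $\psi''(\theta)\le d/\theta^2$ for $\theta>0$.

Either $\Delta_l\le1/(LR)$, or $\Delta_l\le\theta_l/(2L\sqrt d)$. In both cases
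$\Delta_l^2\psi''(\theta)\le L^{-2}$ for $|\theta-\theta_l|\le L\Delta_l$. Taylor's formula gives
\[
\log\E_{\pi_l}e^{u\zeta}=\psi(\theta_l-u\Delta_l)-\psi(\theta_l)+u\Delta_l\psi'(\theta_l)
\le\frac{u^2}{2L^2}\qquad\text{for }|u|\le L .
\]
The tail bound follows from Markov's inequality with $u=\pm L$.

(ii) On $\{|\zeta|\le1\}$ we have $d\pi_{l+1}/d\pi_l=e^\zeta/\E_{\pi_l}e^\zeta\ge e^{-3/2}$. This set
has $\pi_l$-measure at least $1/2$, and $2e^{3/2}<9$.

(iii) By (ii), both $\pi_l$ and $\pi_{l+1}$ dominate $\pi_l'/9$. So their marginal densities
$f,f'$ in any direction satisfy $\int\min\{f,f'\}\ge1/9$. Let $\varsigma,\varsigma'$ be the
standard deviations. Split the integral at distance $5\varsigma$ from the mean of $f$.
Chebyshev's inequality and (F2) give $1/9\le1/25+10\varsigma/\varsigma'$, so that
$\varsigma'\le150\varsigma$. The same holds with the roles exchanged.
\end{proof}

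\begin{lemma}\label{lem:cov}
Let $L\ge C+\log d$, and let $Y_1,\dots,Y_N$ be independent samples from a log-concave density
in dimension at most $d$ with covariance matrix $\Sigma$. Suppose that $N\ge CdL^3$ is even.
Then, with probability at least $1-Ne^{-L}$,
\begin{equation}\label{eq:cov}
\widehat\Sigma:=\frac1N\sum_{i=1}^{N/2}(Y_{2i}-Y_{2i-1})(Y_{2i}-Y_{2i-1})^\top
\quad\text{satisfies}\quad\tfrac12\Sigma\preceq\widehat\Sigma\preceq2\Sigma .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\Sigma=I$. The vectors $(Y_{2i}-Y_{2i-1})/\sqrt2$ are centered and log-concave
with identity covariance. Replace each by zero if its norm exceeds $CL\sqrt d$. By (F4) this
changes $\widehat\Sigma$ with probability at most $Ne^{-L}/2$, and the truncated vectors have a
second moment matrix between $\frac34I$ and $I$. By the matrix Chernoff bound
\cite[Theorem 1.1]{Tropp}, their empirical second moment matrix lies between $\frac12I$ and
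$2I$ except with probability $2d\exp(-N/(CdL^2))\le e^{-L}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vol}]
Let $N=8\lceil C_1nL^5\varepsilon^{-2}\rceil$ with a large universal constant $C_1$, and put
$\eta=20JNe^{-L}$. We then choose $C_0$ so large that
\[
J\eta\le\delta/100,\qquad 3e^{-L/2}\le\varepsilon/(20J).
\]

\medskip\noindent\textbf{Step 1:} \emph{The algorithm.}
We maintain two populations of $N$ points each. Initially all points are drawn
independently from the density proportional to $e^{-\theta_0t}$ on the cone
$\{\max_i|x_i|\le t\}$. Thus $t$ is a sum of $d$ exponential variables with rate $\theta_0$, and
$x$ is uniform in $[-t,t]^n$. The normalizing constant is $Z_*=2^nn!/\theta_0^d$, and
$\P(t>r)\le2^de^{-\theta_0r/2}\le e^{-L}$. The cone contains $\widehat K$ and coincides with it for
$t\le r$. So the initial law is within $e^{-L}$ of $\pi_0$, and
$1-e^{-L}\le Z(\theta_0)/Z_*\le1$.

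Phase $l$, for $l=0,\dots,J-1$, consists of two \emph{moves}. In the first move we compute the
matrix \eqref{eq:cov} from the first population. We change coordinates by its inverse
Cholesky factor and normalize the inequalities. Then we apply the scheme of Theorem
\ref{thm:cost} independently to every point of the second population, with target $\pi_{l+1}$,
$M=9$, accuracy $e^{-L}$, $\sigma=1/C$, and $\tau=C\sqrt{\log d}$. Finally we transform back. The
second move is the same with the populations exchanged.

\medskip\noindent\textbf{Step 2:} \emph{The law of the populations.}
Call the state \emph{ideal} if all $2N$ points are independent and each has exactly its
intended law, $\pi_l$ or $\pi_{l+1}$. Suppose that the state is ideal before a move. Replacing
the law $\pi_l$ of the moving points by $\pi_l'$ changes the joint law by at most $4Ne^{-L}$. By
Lemma \ref{lem:cov}, the matrix computed from the resting population satisfies \eqref{eq:cov}
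except with probability $Ne^{-L}$.

Condition on a resting population for which it does. In the new coordinates $\pi_{l+1}$ is of
the form \eqref{eq:pi}. By Lemma \ref{lem:anneal}(iii), the eigenvalues of its covariance matrix
lie between two universal constants. By (F3), Assumption \ref{ass} holds with the chosen $\sigma$
and $\tau$. The moving points are still independent with law $\pi_l'\le9\pi_{l+1}$. By Theorem
\ref{thm:cost}, their conditional joint law after the move is within $Ne^{-L}$ of
$\pi_{l+1}^{\otimes N}$.

Hence a move takes an ideal state to within $6Ne^{-L}$ of an ideal state. Markov kernels do not
increase total variation distance. By induction, every state of the algorithm is therefore
within $(2+12J)Ne^{-L}\le\eta$ of an ideal state.

\medskip\noindent\textbf{Step 3:} \emph{The cost.}
The linear algebra in one move costs $O(Nd^2+d^3+md^2)=O(Nmn)$. In the conditioned situation of
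Step 2, Theorem \ref{thm:cost} thus bounds the expected cost of the move by some
$D'=\Ot(Nmn)$. The actual situation differs from this one with probability at most
$(7+12J)Ne^{-L}\le\eta$. So for every $B>0$, the cost $W_i$ of the $i$-th move satisfies
$\E\min\{W_i,B\}\le D'+\eta B$.

We give all moves together the budget $B=16JD'/\delta$. Their expected cost is then at most
\[
2JD'+2J\eta B\le3JD'=\Ot(mn^{5/2}\varepsilon^{-2}).
\]
By Markov's inequality the budget is exhausted with probability at most $\delta/4$. The remaining
operations fit into the same cost bound. It suffices to show that, without this budget, each
of (i)--(iii) holds with $\delta/2$ in place of $\delta$.

\medskip\noindent\textbf{Step 4:} \emph{The output.}
At the start of phase $l$ we estimate $Z(\theta_{l+1})/Z(\theta_l)=\E_{\pi_l}e^{\Delta_lt}$ by the
average of $e^{\Delta_lt}$ over the first population. Its relative error is that of the average of
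$e^\zeta$, and $\E_{\pi_l}e^\zeta\ge1$. In an ideal state, all $N$ points satisfy $|\zeta|\le1$ except
with probability $4Ne^{-L}$. By Lemma \ref{lem:anneal}(i) and the Cauchy--Schwarz inequality,
\[
\E_{\pi_l}\big[e^\zeta\1\{|\zeta|>1\}\big]\le3e^{-L/2}\le\varepsilon/(20J).
\]
We apply Hoeffding's inequality to $e^\zeta\1\{|\zeta|\le1\}\in[0,e]$ and use
$N\ge CJ^2L\varepsilon^{-2}$. It follows that the relative error is at most $\varepsilon/(10J)$ except
with probability $5Ne^{-L}$. In the actual state it is exceeded with probability at most $2\eta$.

The measure $\pi_J$ is uniform on $\widehat K$. We have
$\widehat K\cap\{t\ge R\}=K\times[R,2R]$ and $\widehat K\subseteq K\times[0,2R]$. Hence
$p=\pi_J(t\ge R)\ge1/2$, and
\[
\vol(K)=\frac pR\,Z(\theta_0)\prod_{l=0}^{J-1}\frac{Z(\theta_{l+1})}{Z(\theta_l)} .
\]
We replace $Z(\theta_0)$ by $Z_*$, the ratios by their estimates, and $p$ by its frequency in the
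final first population. By Hoeffding's inequality this frequency has relative error at most
$\varepsilon/10$ except with probability $2\eta$. A union bound proves (i), since
$2(J+1)\eta\le\delta/2$. No independence between the phases is used.

In an ideal final state, each population contains at least $N/4$ points with $t\ge R$, except with
probability $e^{-N/8}$. Their $x$-components are independent and uniform in $K$. We compute
$\widehat\Sigma$ by \eqref{eq:cov} from $N/4$ such points of the first population, and return $n$ such
points of the second. Lemma \ref{lem:cov} and Step 2 give (ii) and (iii).
\end{proof}

\begin{remark}
Up to the stated error, the points in (iii) are independent of $\widehat\Sigma$. Each of them is
therefore a warm start in the coordinates defined by $\widehat\Sigma$, and further samples cost
$\Ot(mn)$ each. Successive samples from one chain are not independent, but by Lemma \ref{lem:gap}
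the correlations in the stationary ideal chain decay like $(3/4)^k$ in the number $k$ of flights.
\end{remark}

\section{Examples}\label{sec:ex}

We close with two examples in which Assumption \ref{ass} can be checked directly.

\begin{example}
Let $K$ be a rotated unit cube and $c=0$. Then $m=2n$, the matrix $A$ is in general dense, and
$\kappa=O(1)$. By \eqref{eq:palm}, a flight contains of the order of $n$ collisions on average.
Multiplying $A$ by the new velocity after each of them takes of the order of $n^3$ operations,
which is also the bound for the ball walk in \cite{MV}. The adaptive scheme inspects each facet a
polylogarithmic number of times on average, and it needs $\Ot(n^2)$ operations from a warm start.
\end{example}

\begin{example}
Consider a graph on $\{1,\dots,n\}$ with edge set $E$ and degrees between $1$ and $D$. Let $c=0$ and
\[
K=\{x\in\R^n:\ |x_i|+|x_j|\le1\text{ for all }\{i,j\}\in E\},
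\]
so that $m=4|E|$ and $\nnz(A)=8|E|$. By symmetry the covariance matrix is diagonal, with entries at
most $1$. Given the other coordinates, $x_i$ is uniform on $[-\ell_i,\ell_i]$, where
$\ell_i=1-\max_{j\sim i}|x_j|\le1$. Hence $\pi(|x_j|>1-u)\le u$ for $u\in[0,1]$, and so
$\ell_i\ge1/(2D)$ with probability at least $1/2$. This gives $\Var_\pi(x_i)\ge1/(24D^2)$. By (F3) we
may take $\kappa=O(D\sqrt{\log n})$. From a warm start, a sample costs $\Ot(D|E|)$ operations, which is
nearly linear in $n$ for graphs of bounded degree.
\end{example}

\begin{thebibliography}{99}\small\setlength{\itemsep}{0em}

\bibitem{BGVV} S.~Brazitikos, A.~Giannopoulos, P.~Valettas, and B.-H.~Vritsiou.
\emph{Geometry of Isotropic Convex Bodies}. American Mathematical Society, 2014.

\bibitem{CLW} Y.~Cao, J.~Lu, and L.~Wang. On explicit $L^2$-convergence rate estimate for
underdamped Langevin dynamics. \emph{Arch. Ration. Mech. Anal.} 247, 2023.

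\bibitem{CFTZ} A.~Chalkis, V.~Fisikopoulos, E.~Tsigaridas, and H.~Zafeiropoulos. Geometric
algorithms for sampling the flux space of metabolic networks. In \emph{Proc. SoCG}, 2021.

\bibitem{CPC} A.~Chevallier, S.~Pion, and F.~Cazals. Improved polytope volume calculations based
on Hamiltonian Monte Carlo with boundary reflections and sweet arithmetics.
\emph{J. Comput. Geom.} 13, 2022.

\bibitem{CFS} I.~P.~Cornfeld, S.~V.~Fomin, and Ya.~G.~Sinai. \emph{Ergodic Theory}. Springer, 1982.

\bibitem{CV} B.~Cousins and S.~Vempala. Gaussian cooling and $O^*(n^3)$ algorithms for volume and
Gaussian volume. \emph{SIAM J. Comput.} 47, 2018.

\bibitem{DMS} J.~Dolbeault, C.~Mouhot, and C.~Schmeiser. Hypocoercivity for linear kinetic equations
conserving mass. \emph{Trans. Amer. Math. Soc.} 367, 2015.

\bibitem{DFK} M.~Dyer, A.~Frieze, and R.~Kannan. A random polynomial-time algorithm for
approximating the volume of convex bodies. \emph{J. ACM} 38, 1991.

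\bibitem{EL} A.~Eberle and F.~L\"orler. Space-time divergence lemmas and optimal non-reversible
lifts of diffusions on Riemannian manifolds with boundary. arXiv:2412.16710, 2024.

\bibitem{GKV} K.~Gatmiry, J.~Kelner, and S.~Vempala. Sampling polytopes with Riemannian HMC: faster
mixing via the Lewis weights barrier. In \emph{Proc. COLT}, 2024.

\bibitem{Gris} P.~Grisvard. \emph{Elliptic Problems in Nonsmooth Domains}. Pitman, 1985.

\bibitem{GP} E.~Gryazina and B.~Polyak. Random sampling: billiard walk algorithm.
\emph{European J. Oper. Res.} 238, 2014.

\bibitem{JLLV} H.~Jia, A.~Laddha, Y.~T.~Lee, and S.~Vempala. Reducing isotropy and volume to KLS:
faster rounding and volume algorithms. arXiv:2008.02146, revised version.

\bibitem{KLS} R.~Kannan, L.~Lov\'asz, and M.~Simonovits. Random walks and an $O^*(n^5)$ volume
algorithm for convex bodies. \emph{Random Structures Algorithms} 11, 1997.

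\bibitem{Klartag} B.~Klartag. Logarithmic bounds for isoperimetry and slices of convex sets.
\emph{Ars Inveniendi Analytica}, Paper No.~4, 2023.

\bibitem{KM} A.~V.~Kolesnikov and E.~Milman. Brascamp--Lieb-type inequalities on weighted Riemannian
manifolds with boundary. \emph{J. Geom. Anal.} 27, 2017.

\bibitem{LeeV} Y.~T.~Lee and S.~Vempala. Convergence rate of Riemannian Hamiltonian Monte Carlo and
faster polytope volume computation. In \emph{Proc. STOC}, 2018.

\bibitem{LV06} L.~Lov\'asz and S.~Vempala. Simulated annealing in convex bodies and an $O^*(n^4)$
volume algorithm. \emph{J. Comput. System Sci.} 72, 2006.

\bibitem{LV07} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling
algorithms. \emph{Random Structures Algorithms} 30, 2007.

\bibitem{Lub} B.~D.~Lubachevsky. How to simulate billiards and similar systems.
\emph{J. Comput. Phys.} 94, 1991.

\bibitem{MV} O.~Mangoubi and N.~K.~Vishnoi. Faster polytope rounding, sampling, and volume
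computation via a sub-linear ball walk. In \emph{Proc. FOCS}, 2019.

\bibitem{NSS} A.~Neuenkirch, M.~Sz\"olgyenyi, and L.~Szpruch. An adaptive Euler--Maruyama scheme for
stochastic differential equations with discontinuous drift and its convergence analysis.
\emph{SIAM J. Numer. Anal.} 57, 2019.

\bibitem{Tropp} J.~A.~Tropp. User-friendly tail bounds for sums of random matrices.
\emph{Found. Comput. Math.} 12, 2012.

\end{thebibliography}
\end{document}
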